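\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mb}{\overline{\mathcal M}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mor}{Mor}

\begin{document}

\title{Rational Curves in Fano Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of smooth rational curves of degree $e$ in a very general complex complete intersection of multidegree $(d_1,\dots,d_m)$ in $\PP^n$ is irreducible of the expected dimension for every $e$ if $\sum d_i=n$ and $n-m\ge4$. For $\sum d_i<n$ and $n-m\geq 3$ we prove the same statement, together with flatness of the evaluation map, in every characteristic. This extends the theorem of Beheshti and Kumar from $\sum d_i<\frac{2n}{3}$ to the whole Fano range. The proof degenerates curves of low degree to combs of lines, and reduces curves of high degree to those of low degree.
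\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field, taken to be $\mathbb C$ when we assume characteristic zero. Let $X\subset\PP^n$ be a smooth complete intersection of multidegree $(d_1,\dots,d_m)$, with all $d_i\ge2$, and put
$$d=d_1+\dots+d_m,\qquad D=n-m,\qquad \iota=n+1-d .$$
Thus $D=\dim X$, and $X$ is Fano if and only if its index $\iota$ is positive. Let $R_e(X)$ be the open subscheme of the Hilbert scheme which parametrizes smooth rational curves of degree $e$ in $X$. It is also open in the Kontsevich space $\Mb_{0,0}(X,e)$. Every component of either space has dimension at least $\iota e+D-3$, the \emph{expected dimension}. For hypersurfaces, the basic conjecture is the following.

\begin{conjecture}[Coskun--Harris--Starr \cite{CS}]
Let $X$ be a general Fano hypersurface of dimension at least $3$. Then $R_e(X)$ is irreducible of the expected dimension. If $\iota\ge2$, the evaluation map $ev:\Mb_{0,1}(X,e)\to X$ is flat.
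\end{conjecture}

Harris, Roth and Starr \cite{HRS} proved this for $d<\frac{n+1}{2}$. Riedl and Yang \cite{RY} proved it for $\iota\ge3$, and Tseng \cite{Ts} for $\iota=2$ and $e$ at most about $0.29n$. For general complex complete intersections, Beheshti and Kumar \cite{BK} obtained flatness and irreducibility when $d<\frac{2n}{3}$ and $n\ge20$. The circle method treats every smooth complete intersection when $n$ is exponentially large in the degree \cite{BVY}. For prime Fano threefolds, and for Fano varieties of coindex three, see \cite{LT} and \cite{JO}.

The inductions in \cite{HRS,BK,RY,Ts} rest on the flatness of $ev$. This fails in index one, where covers of lines form a family of dimension $2e+D-4$, which is too large for every $e\ge2$. Our main result treats this case.

\begin{theorem}\label{main}
Let $X$ be a very general complex complete intersection of index one and dimension $D\ge4$. Then for every $e\ge1$, $R_e(X)$ is non-empty and irreducible of dimension $e+D-3$. For $e\ge2$, every morphism $\PP^1\to X$ of degree $e$ which is birational onto its image is a limit of free embeddings. For $e\ge3$, the smooth rational curves of degree $e$ through a general point of $X$ form an irreducible family.
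\end{theorem}

For each fixed $e$, the first assertion therefore holds for general $X$. In higher index our method needs no assumption on the characteristic.

\begin{theorem}\label{flat}
Let $X$ be a general complete intersection of index $\iota\ge2$ and dimension $D\ge3$, in any characteristic. Then for every $e\ge1$:
\begin{itemize}
\item[(a)] $ev:\Mb_{0,1}(X,e)\to X$ is flat of relative dimension $\iota e-2$.
\item[(b)] $\Mb_{0,0}(X,e)$ is a reduced local complete intersection of the expected dimension. It is irreducible unless $\iota=2$ and $e\ge2$. In that case it has two components, one of which consists of covers of lines.
\item[(c)] $R_e(X)$ is non-empty and irreducible of the expected dimension.
\end{itemize}
\end{theorem}

So over $\mathbb C$ and in dimension at least four, $R_e(X)$ is irreducible of the expected dimension for every Fano multidegree. We do not treat index one in positive characteristic or in dimension three, and we prove nothing for $d>n$.

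The main step toward Theorem \ref{main} is the following bound. It shows that lines account for all the excess in index one.

\begin{theorem}\label{bound}
Let $X$ be as in Theorem \ref{main}, and let $M\subset\Mor_e(\PP^1,X)$ be an irreducible family whose general member does not map into a line. If $M$ sweeps out $Y\subset X$, then $\dim M\le e+\dim Y$.
\end{theorem}

\section{Background and Summary}

\subsection{Preliminaries}

Let $H=\bigoplus_iH^0(\PP^n,\cO(d_i))$ and $N=\dim H$. For $F\in H$, let $X_F$ be its zero scheme, which may be singular or of excess dimension. A family of pairs $(F,\text{curve in }X_F)$ is \emph{invariant} if it is preserved by $GL_{n+1}$ and by rescaling $F$.

Unless we say otherwise, $X$ is the geometric generic complete intersection. Its constructible properties hold for general $X$, and a very general complex $X$ is isomorphic to it as a scheme. An irreducible family $T$ of curves on $X$ \emph{spreads out} to an irreducible invariant family $\cT$ which dominates $H$, with $\dim\cT\ge N+\dim T$. We often use that monodromy permutes transitively the components of the geometric generic fiber of an irreducible variety.

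We refer to \cite{FP,HRS,Ko} for the following facts. The stack $\Mb_{0,r}(\PP^n,e)$ is smooth, and the persistence of a given node is locally one equation. In it, $\Mb_{0,r}(X,e)$ is the zero locus of a section of a bundle of rank $de+m$. Hence $ev$ is flat as soon as its fibers have dimension $\iota e-2$. By bend-and-break, a complete $k$-dimensional family in a fiber of $ev$, all of whose domains are irreducible, sweeps out a variety of dimension $k+1$.

A map $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. A stable map with $H^1(f^*T_X)=0$ is a smooth point of the moduli stack, so it lies on a unique component, and any set of its nodes can be smoothed. A free curve attached at one point follows any deformation of the rest. If all components are free, then $ev$ is smooth at every marking.

In characteristic zero, the curves of given degree through a general point are free. A general free curve avoids a given subset of codimension two, and meets a given divisor transversally at general points \cite[II.3]{Ko}. As $X$ has Picard number one, this gives:
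\begin{equation}\label{pic}
\text{a rational map from $X$ which contracts a general free curve is constant.}
\end{equation}

For $D\ge3$, the scheme $F(X)$ of lines in $X$ is smooth and irreducible of dimension $D+\iota-3$ \cite[Th\'eor\`eme 2.1]{DM}. So $H^1(T_X|_L)=0$ for all lines $L$. The lines through a general point are cut out in $\PP^{n-1}$ by general forms of degrees $1,\dots,d_i$ for $1\le i\le m$. If $\iota\ge2$ they are therefore free. They form an irreducible family if $\iota\ge3$, and there are $\prod d_i!\ge4$ of them if $\iota=2$.

\subsection{Outline of the proofs}

Suppose that too many curves of degree $e\le D$ pass through a point or meet a line. As in \cite{RY}, we let $X$ vary with the curves. A Hilbert function estimate shows that the curves are close to being linearly normal. We can then degenerate them to a comb of lines in good position, while controlling the dimension of the family (Section 4). The excess survives in the limit, and there it contradicts a bound on families of lines meeting a line (Section 3). This gives flatness for $\iota\ge2$, and bounds on the loci swept out by curves of low degree for $\iota=1$ (Section 5).

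In Section 6 we break a family of maps of any degree while fixing the images of many points, a device also used in \cite{JLR}. We count only the positions of these points. Covers of lines then do no harm, and Theorem \ref{bound} follows from the bounds in low degree. Irreducibility is proved in Section 7.

\section{Lines in complete intersections}

We impose the equations of a family of lines one at a time, following the method of Pukhlikov \cite{Pu}. We use that $\dim AB\ge\dim A+\dim B-1$ for non-zero spaces $A,B$ of sections of line bundles on an integral variety. Note that $d-m=D-\iota+1$.

\begin{lemma}\label{point}
Consider an irreducible family of triples $(F,p,L)$ with $p\in L\subset X_F$. Suppose that, for its general member, $L$ lies on a component $\Sigma$ of the scheme of lines in $X_F$ through $p$ of dimension $u\ge\max(1,\iota-1)$. Then the family has dimension at most $N+\iota-2$. In particular, the lines through any point of $X$ form a family of dimension at most $\max(0,\iota-2)$.
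\end{lemma}

\begin{proof}
Fix $p=(1:0:\dots:0)$ and write $F_i=\sum_{j=1}^{d_i}x_0^{d_i-j}F_{ij}$. The $d$ forms $F_{ij}$ cut out the lines through $p$. Put $x=u-\iota+2\ge1$. Let $\PP(W)$ be the span of $\Sigma$, and $\sigma=\dim W\ge2$. Order the equations, and choose irreducible varieties
$$\PP(W)=V_0\supset V_1\supset\dots\supset V_d=\Sigma$$
such that $V_k$ is a component of the zero locus on $V_{k-1}$ of the $k$-th equation. Call this equation \emph{idle} if $V_k=V_{k-1}$. Exactly $\sigma-1-u$ equations are not idle. So $n-\sigma+x$ are idle, and at least $D-\sigma+x$ of these have $j\ge2$.

Given $W$ and the first $k-1$ equations, there are finitely many possibilities for $V_{k-1}$. Vanishing on it imposes at least $\sigma$ conditions on the $k$-th equation, and at least $2\sigma-1$ if $j\ge2$. As $W$ depends on $\sigma(n-\sigma)$ parameters, $F$ satisfies at least
$$x\sigma+(\sigma-1)\max(0,D-\sigma+x)\ \ge\ D+x$$
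conditions besides vanishing at $p$. The family thus has dimension at most $n+(N-m)-(D+x)+u=N+\iota-2$. If it dominated $H$ and contained $\Sigma$, its dimension would be at least $N+u$, which gives the last statement.
\end{proof}

Fix a line $\ell$, and let $H_\ell\subset H$ be the space of $F$ vanishing on it. Let $\cL$ be the $n$-dimensional variety of lines which meet $\ell$ and differ from it. There is a map $(a,z):\cL\to\PP^1\times\PP^{n-2}$ with fibers $\mathbb A^1$. Here $a$ is the point of intersection with $\ell$, and the \emph{direction} $z$ is the image under projection from $\ell$.

Write $F\in H_\ell$ as $F_i=\sum_{j=1}^{d_i}F_{ij}(a;z)$, with $F_{ij}$ of bidegree $(d_i-j,j)$. Expanding $F_i$ along a line of $\cL$, we see that the locus $\Sigma_F(\ell)\subset\cL$ of lines in $X_F$ is cut out by $d$ equations. We order them by increasing $j$. Where the earlier equations vanish, the equation $(i,j)$ is $F_{ij}(a;z)$ plus a term depending only on the $F_{ij'}$ with $j'<j$. The \emph{excess} of a component of $\Sigma_F(\ell)$ of dimension $u$ is $u-(\iota-1)\ge0$.

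\begin{proposition}\label{line}
Let $Z\subset H_\ell$ be irreducible. Suppose that for general $F\in Z$ we are given components $\Sigma_1,\dots,\Sigma_q$ of $\Sigma_F(\ell)$, not necessarily distinct, with excesses $x_1\ge\dots\ge x_q\ge1$. Let $\sigma(v)$ be the dimension of the vector space spanned by the directions of the $\Sigma_\alpha$ with $x_\alpha\ge v$. Then
$$\codim(Z,H_\ell)\ \ge\ D-2+\sum_{v=1}^{x_1}\min(2\sigma(v),D).$$
\end{proposition}

\begin{proof}
Let $W_\alpha$ be spanned by the directions of $\Sigma_1,\dots,\Sigma_\alpha$, and let $\Pi_\alpha\supset\ell$ be the corresponding linear subspace of $\PP^n$. Put $\sigma_\alpha=\dim W_\alpha$, $\sigma_0=0$ and $\nu_\alpha=\sigma_\alpha-\sigma_{\alpha-1}$. The flag $(W_\alpha)$ depends on $\sum\nu_\alpha(n-1-\sigma_\alpha)$ parameters. For a fixed flag, we count the conditions on $F|_{\Pi_\alpha}$ given $F|_{\Pi_{\alpha-1}}$. Let $c_\alpha$ be their number minus $\nu_\alpha(n-1-\sigma_\alpha)$, with $c_\alpha=0$ if $\nu_\alpha=0$. Then $\codim Z\ge\sum c_\alpha$.

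Fix $\alpha$ with $\nu_\alpha>0$ and drop the index. Let $u=\dim\Sigma$, and let $\tau\ge\nu$ be the dimension of the span of the directions of $\Sigma$ alone. Choose a chain $V_0\supset\dots\supset V_d=\Sigma$ as in Lemma \ref{point}, where $V_0$ is the $(\sigma+1)$-dimensional variety of lines of $\cL$ in $\Pi_\alpha$. There are $n-1-\sigma+x$ idle equations. At least $D-1-\sigma+x$ of them have $j\ge2$, and at least as many have $j<d_i$.

We may add to $F_{ij}$ any product of a linear form vanishing on $W_{\alpha-1}$ with a form of bidegree $(d_i-j,j-1)$. So vanishing on a variety containing $\Sigma$ imposes at least $\nu$ conditions on the equation $(i,j)$. It imposes $\tau-1$ more if $j\ge2$, and one more if $j<d_i$ and $a$ is non-constant on $\Sigma$. In particular $c_\alpha\ge x\nu$.

Suppose first that $a$ is non-constant on $\Sigma$. If $\sigma\le D-1$, we get
\begin{equation}\label{scroll}
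c_\alpha\ge x\nu+(D-1-\sigma+x)\tau\ge2x\nu+(D-1-\sigma)\tau .
\end{equation}

Suppose next that $a$ is constant on $\Sigma$. Let $k$ be the first index for which $a$ is constant on $V_k$. Then $V_k$ is a component of a fiber of $a$ on $V_{k-1}$, so it depends on one parameter. The $k$-th equation, which is not idle, therefore satisfies at least $\nu-1$ conditions, and $\tau-1$ more if $j\ge2$. At least $D-\sigma+x$ equations with $j\ge2$ are idle or equal to this one.

The lines through the point $a(\Sigma)$ in the span of $\ell$ and $\Sigma$ form a $\PP^\tau$. If $\Sigma$ were dense in it, that span would lie in $X_F$, and $\Sigma$ would not be a component of $\Sigma_F(\ell)$. So $x\le u\le\tau-1$. It follows that $(\nu-1)+x(\tau-1)\ge x\nu$, and for $\sigma\le D-1$ we get
\begin{equation}\label{cone}
c_\alpha\ge x\nu+(\nu-1)+(D-\sigma+x)(\tau-1)\ge2x\nu+(D-\sigma)(\tau-1).
\end{equation}

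For $\alpha=1$ we have $\sigma=\nu=\tau$. If $\sigma_1\le D-2$, then \eqref{scroll} and \eqref{cone} give $c_1\ge2x_1\sigma_1+D-2$. For the other $\alpha$ we have $c_\alpha\ge2x_\alpha\nu_\alpha$ when $\sigma_\alpha\le D-1$, and $c_\alpha\ge x_\alpha\nu_\alpha$ always. Since $\sigma(v)=\sum_{x_\alpha\ge v}\nu_\alpha$, summing proves the proposition in this case.

If $\sigma_1\ge D-1$, it suffices to show that $c_1\ge x_1D+D-2$. For $\sigma_1=D-1$ this follows from $c_1\ge2x_1(D-1)$. Let $\sigma_1\ge D$. If $a$ is constant on $\Sigma_1$, or if some idle equation has $j\ge2$, we found $c_1\ge x_1\sigma_1+\sigma_1-1$, which is enough.

Otherwise some equation with $j=1$ is idle and no equation with $j\ge2$ is. The former vanishes on a variety $V$ of dimension at least $u+d-m>D$, on which $a$ is non-constant. The forms of bidegree $(d_i-1,1)$ which vanish on a general fiber of $a$ give at least $\sigma_1$ independent sections on $V$. The directions of that fiber span a space of dimension at least $\dim V-1\ge D$. So this equation satisfies at least $\sigma_1+D$ conditions, and $c_1\ge x_1\sigma_1+D$.
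\end{proof}

A \emph{comb} is a line $\ell$, the \emph{handle}, with lines of $\cL$, the \emph{teeth}, attached at distinct points. It is in \emph{good position} if, whenever $j\ge1$ teeth have directions spanning a space of dimension $\sigma$, we have $j\le2\sigma-1$. For adjacent lines $L,L'$ in $X_F$, the \emph{excess of $L'$ over $L$} is the largest excess of a component of $\Sigma_F(L)$ through $L'$.

\begin{corollary}\label{comb}
Let $\cC$ be an irreducible family of pairs $(F,\text{tree of lines in }X_F)$.
\begin{itemize}
\item[(i)] Suppose that the general tree is a comb in good position with $b\le D-1$ teeth, and that $\dim\cC>N+\iota-2+b(\iota-1)$. Then none of its lines has positive excess over an adjacent line, and none lies on a component $\Sigma$ as in Lemma \ref{point}.
\item[(ii)] Suppose that $\iota=1$ and $2e\le D$, and that the general tree consists of two combs with $e-1$ teeth each, joined along their handles. Suppose that the $e$ lines adjacent to either handle have independent directions, and that $\dim\cC>N$. Then no line has positive excess over an adjacent handle.
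\end{itemize}
\end{corollary}

\begin{proof}
The pairs $(F,\ell)$ form a variety of dimension $N+D+\iota-3$.

(i) Let $\xi$ be the sum of the excesses of the teeth over the handle. If $j$ teeth have excess at least $v$, then $j+1\le\min(2\sigma(v),D)$. So if $\xi>0$, Proposition \ref{line} gives $\codim Z\ge D-1+\xi$ for the locus $Z$ of equations which occur with a given handle. Then $\dim\cC\le N+\iota-2+b(\iota-1)$, a contradiction.

So $\xi=0$. Forgetting all teeth but one leaves a family of dimension greater than $N+\iota-2+(\iota-1)$. We apply what we have just proved to it, with the roles of the two lines exchanged. Forgetting all lines but one then leaves a family of dimension greater than $N+\iota-2$, and Lemma \ref{point} applies.

(ii) Let $\xi_1\ge\xi_2$ be the sums of the excesses over the two handles. If $\xi_1>0$, Proposition \ref{line} for the first handle gives $\codim Z\ge D-2+2\xi_1$. Then $\dim\cC\le N-2\xi_1+\xi_1+\xi_2\le N$, a contradiction.
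\end{proof}

\section{Rational curves in projective space}

Let $\widetilde C$ be a chain of at most three smooth rational curves, embedded in $\PP^E$ by a complete linear series of degree $E$. Such a curve is determined up to projective equivalence by the degrees of its components. Maps $f:\widetilde C\to\PP^n$ with these degrees are given by linear maps.

Let $\cT$ be an irreducible invariant family of pairs $(F,f)$ with $f(\widetilde C)\subset X_F$, where $f$ is regarded as a stable map. Assume that the general $f$ is birational onto its image. Put
$$\kappa=N+\iota E+D-3-\#\{\text{nodes of }\widetilde C\}-\dim\cT,$$
the amount by which $\cT$ falls short of the expected dimension.

Let $\PP^s$ be the span of the general curve and $t=E-s$. The kernels of the linear maps fill a subvariety of the Grassmannian of $t$-dimensional subspaces of an $(E+1)$-dimensional space. Let $\gamma$ be its codimension. Let $h$ be the Hilbert function of the general image, and put
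$$\delta_k=kE+1-h(k),\qquad\delta=\sum_i\delta_{d_i}.$$
The maps which occur have codimension $t(n-s)+\gamma$, and each imposes $dE+m-\delta$ conditions on $F$. Therefore
\begin{equation}\label{basic}
\kappa\ge t(n-s)+\gamma-\delta .
\end{equation}
The difference of the two sides is the codimension of the fiber of $\cT$ over a general $f$ in the space of all $F$ vanishing on $f(\widetilde C)$.

Let $\Gamma$ be a general hyperplane section of the image, so that $h(k)-h(k-1)\ge h_\Gamma(k)$. We call $f$ \emph{tame} if $h_\Gamma(2)=E$. In that case $\delta_k\le\delta_2\le t$ for $k\ge2$, so $\delta\le mt$ and
\begin{equation}\label{tame}
\kappa\ge t(D-s)+\gamma+(mt-\delta).
\end{equation}

We use two known facts. First, an irreducible curve of degree $e$ spanning $\PP^r$ satisfies Castelnuovo's inequality
$$h_\Gamma(k)\ge\min(e,k(r-1)+1).$$
This holds in every characteristic; see \cite{Ba} and \cite[\S2]{BM}. Second, in characteristic zero, a finite set with at most $2k+1$ points in each $k$-plane imposes independent conditions on quadrics \cite{EK}. So an irreducible curve is tame if $e\le2r-1$. In characteristic zero, the following are also tame:
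\begin{itemize}
\item the union of a line with an irreducible curve such that $e\le2r-2$;
\item the union of two rational normal curves of the same degree with different spans.
\end{itemize}
The first case follows from the general position of the hyperplane section. In the second, no point of the hyperplane section of one curve lies in the span of the other.

Irreducible curves of small span are handled by the next lemma.

\begin{lemma}\label{small}
Let $T$ be an irreducible family of irreducible rational curves of degree $e$ on $X$, whose general member spans a $\PP^r$ with $r\ge2$. Let $\cT$ be its spreading out.
\begin{itemize}
\item[(i)] Suppose $\iota\ge2$, $e\ge2r$ and $2e\le D+1$. Then $\kappa>0$. If also $2e\le D$, and the general span is not a plane contained in $X$, then $\kappa\ge D-1$.
\item[(ii)] Suppose that $\iota=1$, that the characteristic is zero, and that $e\ge2r-1$. If $r=2$, then $\kappa\ge D-2$. The same holds for $r\ge3$ if $e\le D-1$ and the curves of $T$ through some point $p$ sweep out a variety of dimension at least $e$.
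\end{itemize}
\end{lemma}

\begin{proof}
Here $t=e-r\ge r-1$. Put $\varphi(k)=h(k)-kr-1$. Then $\varphi(1)=0$, and Castelnuovo's inequality and \eqref{basic} read
$$\varphi(k)-\varphi(k-1)\ge\min(t,(k-1)(r-1)),\qquad\kappa\ge\sum_i\varphi(d_i)+(\iota-1-r)t+\gamma .$$
In particular $\varphi(d_i)\ge(d_i-1)(r-1)$. If $r=2$ and the plane is not in $X$, then some $d_i\ge e=t+2$. For this $i$ the bound improves by $\binom{t+1}{2}-1$.

(i) We get $\kappa\ge(r-1)(D-\iota+1)+(\iota-1-r)t\ge(r-1)(D-1-t)>0$. If $r\ge3$ and $2e\le D$, this is at least $D+4$. If $r=2$, then $t\ge2$ and the improvement is at least $t$.

(ii) By Lemma \ref{point}, $X$ contains no plane. So for $r=2$ we have $\kappa\ge D-2t+\binom{t+1}2-1\ge D-2$. Let $r\ge3$, and note that $D-t\ge r+1$.

Suppose that the general curve lies on a quadric in its span. That quadric has an equation $x_0x_1=q(x_2,\dots,x_r)$. The last $r-1$ coordinates of $f$ determine the first two up to a scalar and finitely many choices. Hence $\gamma\ge2e+2-\binom{r+2}2$, and
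$$\kappa\ge D+(r-2)(D-t)+2r+2-\tbinom{r+2}2\ge D+\tfrac12(r^2-r-2)\ge D .$$

Otherwise $\varphi(2)=\binom r2$. With $\mu=\min(t,2r-2,\binom r2)$ we get $\varphi(d_i)\ge(d_i-1)\mu$ and $\kappa\ge\mu D-rt$. If $\mu=t$, then $\kappa\ge(r-1)(D-r)\ge D-2$. If $\mu=2r-2$, then $\kappa\ge(r-2)D$. In the remaining case $r=\mu=3$ and $\kappa\ge3(D-t)$, which is at least $D-2$ for $t\le10$.

So let $r=3$ and $t\ge11$. By B\'ezout's theorem the curve lies on at most one cubic surface. Hence $\varphi(3)\ge9$, and $\varphi(k)\ge6k-9\ge3(k-1)+k$ for $k\ge3$. Thus
$$\kappa\ge3(D-t)+\sum_{d_i\ge3}d_i .$$
The quadrics among the equations of $X$ contain the span of each curve. The lines through $p$ in these quadrics therefore form a family of dimension at least $e-1$. Only finitely many of them lie in $X$, so $\sum_{d_i\ge3}d_i\ge e-1$. This gives $\kappa\ge D$.
\end{proof}

The closure of $\cT$ is taken in the space of stable maps to $\PP^n$, with the nodes of $\widetilde C$ remembered.

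\begin{lemma}\label{degen}
Suppose that $E\le D$ and $t(D-s)+\gamma\le c\le D-3$. Let $\widetilde C_0\subset\PP^E$ be a non-degenerate tree of $E$ lines which is a specialization of $\widetilde C$ and has $b'$ more nodes. Then the closure of $\cT$ contains an irreducible family $\cC$ of trees of lines of this shape, with $\dim\cC\ge\dim\cT-b'$, whose general member has the following property. If $j$ of its lines form a connected set spanning a $\PP^{s'}$ with $s'<j$, then $(j-s')(D-s')\le c$. In particular, if the tree is a comb, it is in good position.
\end{lemma}

\begin{proof}
Choose a one-parameter family of projective transformations of $\PP^E$ which moves $\widetilde C$ to $\widetilde C_0$ in the limit. The variety of kernels has a limit of codimension $\gamma$ in the Grassmannian. Let $K$ be a general point of a component of this limit.

A connected set of $j$ lines of $\widetilde C_0$ spans a vector space of dimension $j+1$. Suppose that $K$ meets it in dimension $t'=j-s'>0$. This is a Schubert condition of codimension $t'(s-s')$, so $t'(s-s')\le\gamma$. Also $t'\le t$. Hence
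$$t'(D-s')\le t(D-s)+\gamma\le c .$$
This forces $s'\ge3$, so a linear map with kernel $K$ defines a stable map $f_0$ on $\widetilde C_0$. It is a limit of maps occurring in $\cT$. By rescaling $F$, the pair $(0,f_0)$ lies in the closure of $\cT$.

Near this point the trees of the given shape are cut out by $b'$ equations. Take for $\cC$ a component of the intersection through $(0,f_0)$. The required property is open.

For a comb, let the set consist of the handle and $j-1$ teeth. Since $s'<j\le D$, the inequality gives $t'-1\le s'-3$. So $j-1\le2(s'-1)-1$, which is good position.
\end{proof}

We also need a bound on non-free rational normal curves of fairly high degree.

\begin{lemma}\label{nonfree}
Assume characteristic zero, $\iota=1$ and $D\ge4$. Let $C$ be a rational normal curve of degree $e$ with $D/2<e<D$. In the space of $F$ vanishing on $C$, the locus where $X_F$ is smooth of dimension $D$ along $C$ and $C$ is not free has codimension at least $D-e$.
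\end{lemma}

\begin{proof}
Let $\Pi$ be the span of $C$. Write $\cO(k)$ for the line bundle of degree $k$ on $C$. Then $N_{C/\Pi}=\cO(e+2)^{e-1}$ and $N_{C/\PP^n}=N_{C/\Pi}\oplus\cO(e)^{n-e}$. The curve is not free when some functional $\lambda\ne0$ kills the image of
$$dF:H^0(N_{C/\PP^n}(-1))\longrightarrow\bigoplus_iH^0(\cO(d_ie-1)).$$
Such a $\lambda$ cannot kill all multiples of a non-zero form of degree $e-1$. Indeed, $dF$ is surjective after restriction to any divisor of degree $e-1$.

Fix $F|_\Pi$, and let $j$ be the dimension of the kernel of $dF$ on $H^0(N_{C/\Pi}(-1))$. The functionals killing the image of this subspace form a projective space of dimension $e(n-e)-e+1+j$. The $n-e$ derivatives of $F$ normal to $\Pi$ are arbitrary along $C$, and each $\lambda$ as above imposes $e$ conditions on each of them. So non-freeness imposes at least $e-1-j$ further conditions. If $j=0$ we are done.

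It remains to bound the locus of $F|_\Pi$ with a given $j\ge1$. For $0\ne\xi\in H^0(N_{C/\Pi}(-1))$, let $\rho(\xi)$ be the rank of $Q\mapsto dQ(\xi)$ on the quadrics of $\Pi$ containing $C$.

We claim that $\rho(\xi)\ge e-1$. Choose $e-1$ general points of $C$. Projection from all but one of them, say $x$, maps $C$ onto a conic. The cone over this conic is singular at the other points, and its tangent hyperplane at $x$ does not contain the direction $\xi(x)$. These $e-1$ cones prove the claim. For general $\xi$ we even have $\rho(\xi)\ge e$. Indeed, the values of $\xi$ at $e$ points are arbitrary, there are $\binom e2\ge e$ independent quadrics, and none is singular along $C$.

The equation $dF(\xi)=0$ imposes at least $\sum_i(\rho(\xi)+(d_i-2)e)$ conditions. This is at least $De-m$, and it is larger for general $\xi$. The $\xi$ form a projective space of dimension $e^2+e-3$, and a given $F$ is killed by a $\PP^{j-1}$ of them. So our locus has codimension at least $De-m+1-(e^2+e-3)+(j-1)$. Adding $e-1-j$ and using $m\le D$, we obtain
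$$e(D-e)-m+2\ \ge\ (e-1)(D-e-1)+1\ \ge\ D-e .\qedhere$$
\end{proof}

\section{Flatness and curves of low degree}

We first record a consequence of Corollary \ref{comb}(i). Take a comb of degree $e$ satisfying its conclusion, and mark any point on it. In the fiber of $ev$, the combs near it form a family of dimension at most $\max(0,\iota-2)+(e-1)(\iota-1)$. To see this, choose the lines successively, starting with one through the marked point. The combs are cut out by $e-1$ equations. Hence
\begin{equation}\label{local}
\text{the fiber of $ev$ has local dimension at most }\iota(e-1)+\max(0,\iota-2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{flat}(a)]
For $e=1$ this is Lemma \ref{point}. Let $e\ge2$, and assume flatness in lower degrees. Then the maps with reducible domain have dimension at most $\iota e-3$ in each fiber of $ev$.

Suppose that a component $T$ of the fiber over $p$ has dimension at least $\iota e-1$. The boundary is locally cut out by one equation, so $T$ does not meet it. By bend-and-break, $T$ sweeps out a variety of dimension at least $\iota e$. Thus $\iota e\le D$. Only finitely many degrees are involved, so it is enough to reach a contradiction for the geometric generic $X$.

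By flatness in lower degrees, the general member of $T$ is birational onto its image, and it does not span a plane contained in $X$. Forget the marked point and spread out. Then $\kappa\le D-2$. Every point of the closure of $\cT$ admits a marking at which the fiber of $ev$ has local dimension at least $\iota e-1$, by semicontinuity. By Lemma \ref{small}(i) the curves are tame, so $t(D-s)+\gamma\le D-2$.

If $t(D-s)+\gamma\le D-3$, Lemma \ref{degen} gives a family of combs in good position with $e-1$ teeth. Its dimension is at least $N+(\iota-1)e$. Corollary \ref{comb}(i) applies, and \eqref{local} is a contradiction.

So equality holds in \eqref{basic} and \eqref{tame}, with $\kappa=D-2$. As $2e\le D$, this forces $t=1$, $\gamma=e-3$ and $\delta_2=1$. The curves are projections of the rational normal curve from points $w$ which fill a threefold. Since $\delta_2=1$, the hyperplane $w^\perp\subset H^0(\cO_{\PP^1}(e))$ is isotropic for a non-zero Hankel form. This form has rank at most two, so it is supported on a divisor of degree two, and $w$ lies in the span of that divisor. Thus the threefold is the secant variety, and $\cT$ is dense in the family of all pairs $(F,\text{nodal curve in }X_F)$.

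Specialize the nodal curve to the cycle of $e$ lines joining $e$ coordinate points. It has the same Hilbert function $ke$. So this cycle, with any $F$ vanishing on it, lies in the closure of $\cT$.

We show that each line $L$ of the cycle is free for general such $F$. The $n-1\ge d$ normal derivatives of $F$ along $L$ lie in the $d$-dimensional space $\bigoplus H^0(\cO_L(d_i-1))$. They are arbitrary, except that the derivative toward a neighboring vertex vanishes at the corresponding end of $L$. For $e=3$ one derivative vanishes at both ends, but then some $d_i\ge3$, because the plane of the general curve is not in $X$. In all cases the derivatives span the space for general $F$, so $L$ is free. The fiber of $ev$ then has local dimension $\iota e-2$ at every marking, a contradiction.
\end{proof}

For the rest of this section, and in Section 6, the characteristic is zero, $\iota=1$ and $D\ge4$.

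\begin{proposition}\label{sweep}
The irreducible rational curves of degree $e$ in $X$ which pass through a given point, or which meet a given line, sweep out a set of dimension at most $e$.
\end{proposition}

\begin{proof}
We may assume $e\le D-1$. Suppose that an irreducible family $T$ violates the statement. Then $\dim T\ge e$, so its spreading out has $\kappa\le D-3$. The curves of $T$ through a suitable point sweep out dimension at least $e$. By Lemma \ref{small}(ii), either $e=1$ or $e\le2r-2$.

If the curves pass through a point, they are tame. By \eqref{tame} and Lemma \ref{degen}, the closure of $\cT$ contains a family of combs in good position of dimension at least $N+1$. By \eqref{local}, the fiber of $ev$ has local dimension at most $e-1$ at every marking of the general comb. This contradicts semicontinuity.

If the curves meet a line $L$, let $\cT$ be instead the spreading out of the family of unions $L\cup C$ with $C\in T$. These are tame of degree $E=e+1\le D$, and again $\kappa\le D-3$. Specialize to a comb with $e$ teeth, one of which is the limit of $L$. We get a family of combs in good position of dimension at least $N+1$. By Corollary \ref{comb}(i), the general comb is isolated among combs once $F$ and that tooth are fixed. So the stable maps of degree $e$ attached to that tooth have local dimension at most $e-1$ there. This again contradicts semicontinuity.
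\end{proof}

In particular each line of $X$ meets only finitely many lines. For $Z\subset X$, let $Y_e(Z)$ be the set of points joined to $Z$ by a chain of rational curves of total degree at most $e$. Applying the proposition to the successive links of a chain gives
\begin{equation}\label{chains}
\dim Y_e(p)\le e,\qquad\dim Y_e(L)\le e
\end{equation}
for every point $p$, every line $L$ and every $e\ge1$.

\begin{proposition}\label{inside}
Let $Y\subsetneq X$ be a subvariety and $e\ge2$. The irreducible rational curves of degree $e$ in $Y$ through a general point of $Y$ sweep out a set of dimension at most $e-1$.
\end{proposition}

\begin{proof}
Suppose not. Then $e\le\dim Y\le D-1$, and there is an irreducible family $T$ covering $Y$ whose members through a general point sweep out dimension at least $e$. These members form a family of dimension at least $e-1$, so they are not free in $X$. Also $\dim T\ge\dim Y+e-2\ge2e-2$, so $\kappa\le D-1-e$.

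If $t\ge1$, then Lemma \ref{small}(ii) or \eqref{tame} gives $\kappa\ge\min(D-2,D-e+1)$. So $t=0$, and the curves are rational normal. If $2e>D$, this contradicts Lemma \ref{nonfree}.

Let $2e\le D$. Consider unions $C_1\cup C_2$ of two general members of $T$ through a general point of $Y$. They form a family of dimension at least $3e-2$, and for fixed $C_1$ a family of dimension at least $e$. The two spans differ, since otherwise $X$ would contain a $\PP^e$. So the unions are tame, and their spreading out has $\kappa\le D-2-e$.

Apply Lemma \ref{degen} with $c=D-2-e$, specializing to two combs joined along their handles. The resulting family has dimension at least $N+e$. Any $e+1$ connected lines of its general member span a $\PP^{e+1}$, since otherwise $D-s'\ge D-e>c$. By Corollary \ref{comb}(ii), the second comb is isolated among combs once $F$ and the first comb are fixed. So the stable maps of degree $e$ attached to the first comb have local dimension at most $e-1$ there, a contradiction.
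\end{proof}

\section{Non-free curves in index one}

The next lemma is the one place where infinitely many conditions are imposed on $X$. Its proof is the method of Voisin \cite{Vo}; compare \cite[Theorem 7.2]{BP}.

\begin{lemma}\label{fano}
The variety $F(X)$ contains no rational curve.
\end{lemma}

\begin{proof}
Let $G$ be the Grassmannian of lines. Let $\mathcal E$ be the bundle on $G$ with fibers $\bigoplus H^0(\cO_L(d_i))$, and let $\mathcal K$ be the kernel of $H\otimes\cO_G\to\mathcal E$. Then $\mathcal K$ is a quotient of a sum of copies of the bundle of linear forms vanishing on $L$. So $\mathcal K(1)$ is globally generated.

Let $f:\PP^1\to F(X)$ have Pl\"ucker degree $\epsilon>0$. Since $X$ is generic, $f$ deforms with $X$. So the space
$$\widetilde H=\{(F',\xi)\in H\oplus H^0(f^*T_G):F'+dF(\xi)=0\text{ in }H^0(f^*\mathcal E)\}$$
surjects onto $H$. The kernel of $\widetilde H\otimes\cO\to f^*\mathcal E$, $(F',\xi)\mapsto F'$, is the sum of $f^*\mathcal K$ and a trivial bundle. It maps to $f^*T_{F(X)}$ by $\xi$. This map is surjective: every tangent vector to $G$ comes from $\mathfrak{gl}_{n+1}$, and each element of $\mathfrak{gl}_{n+1}$ gives an element of $\widetilde H$.

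So the $D-2$ summands of $f^*T_{F(X)}$ have degree at least $-\epsilon$, and one has degree at least $2$. But $K_{F(X)}=\cO(\sum\binom{d_i}2-1)$ and $\sum\binom{d_i}2\ge D$. We get $2-(D-3)\epsilon\le-(D-1)\epsilon$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
We use induction on $e$. If $Y=X$, the general member is free and the bound holds. So let $y=\dim Y<D$, and suppose $\mu=\dim M>e+y$. We may assume that $M$ is invariant under $PGL_2$.

The variety $Y$ is not covered by lines. If it were, exactly one line of $Y$ would pass through a general point, because each line meets only finitely many others. The general member of $M$ would then give a rational curve in $F(X)$. Since finitely many lines pass through each point, the lines in $Y$ form a family of dimension at most $y-2$.

Let $x\in Y$ be general. We claim that
\begin{equation}\label{save}
\text{chains in $Y$ of degree at most $e'$ starting at $x$ sweep out dimension at most $e'-1$}
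\end{equation}
for $1\le e'\le e$. The first link of such a chain is not a line. If its degree is $e_1$, it sweeps out dimension at most $e_1-1$ by Proposition \ref{inside}. The remaining links are bounded by \eqref{chains}.

Choose distinct points $t_1,t_2,\ldots\in\PP^1$. Let $M_k\subset Y^k$ be the closure of the image of $M$ under evaluation at $t_1,\dots,t_k$. Choose $k\ge1$ with $\dim M_k<\mu=\dim M_{k+1}$. Let $\overline M$ be the closure of the family of graphs in the space of stable maps to $\PP^1\times Y$, with marked points over $t_1,\dots,t_{k+1}$. A point of the boundary $\partial\overline M$ consists of the graph of a map $f_0$ of degree $e_0<e$, together with vertical trees.

Take a general fiber of $\overline M\to M_k$, and a component $W$ of it which meets $M$. It has dimension $w=\mu-\dim M_k\ge1$, and evaluation at $t_{k+1}$ is generically finite on it. By the rigidity lemma, $W$ contains no complete curve of maps from $\PP^1$ along which this evaluation varies. Cutting by $w-1$ general hyperplanes, we see that the image of $W\cap\partial\overline M$ under this evaluation has dimension at least $w-1$.

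So some component $B$ of $\partial\overline M$ dominates $M_k$ and has image of dimension at least $\mu-1\ge e+y$ in $Y^{k+1}$. We show that this image has dimension at most $e+y-1$.

At a general point of $B$, let $J$ be the set of $i$ for which there is a vertical tree over $t_i$, and let $e_i\ge1$ be its degree. Then $e_0+\sum_Je_i\le e$. The image $y_i$ of the $i$-th marked point is $f_0(t_i)$ if $i\notin J$. If $i\in J$, it is joined to $f_0(t_i)$ by a chain in $Y$ of degree at most $e_i$.

\emph{Case 1: $f_0$ maps onto a line $L$.} For $i\le k$ the point $y_i$ is general in $Y$, so it is not on $L$, and $i\in J$. By \eqref{chains}, the image of $B$ has dimension at most
$$(y-2)+\sum_Je_i+1\le e+y-2 .$$

\emph{Case 2: $f_0$ is constant, or does not map into a line.} Let $M_0$ be the family of the maps $f_0$, and $M_0'$ its saturation under $PGL_2$. By induction, $\dim M_0'\le e_0+y$, with equality only if $M_0'$ sweeps out $Y$. This is also clear when $e_0=0$. By \eqref{chains}, the image of $B$ has dimension at most $\dim M_0+\sum_Je_i$.

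This is at most $e+y-1$ unless $\dim M_0=e_0+y$ and $J\ne\emptyset$. In that case $M_0$ is dense in $M_0'$, so each $f_0(t_i)$ is a general point of $Y$. Then \eqref{save} improves the bound by one.
\end{proof}

Every component of $\Mor_e(\PP^1,X)$ has dimension at least $e+D$. So we obtain:

\begin{corollary}\label{free}
The general member of each component of $\Mor_e(\PP^1,X)$ is free or maps into a line.
\end{corollary}

\section{Dimension and irreducibility}

Call a component of $\Mb_{0,0}(X,e)$ \emph{main} if its general member has irreducible domain and is birational onto its image. Degree $\nu\geq 2$ covers of a family of curves of degree $e'$ of the expected dimension form a family of the expected dimension only if $\iota e'=2$, or of larger dimension if $\iota e'=1$. We break and glue free curves in the manner of \cite{HRS,LT}. Two remarks will be used repeatedly.

First, let $P\to B$ be a family of curves attached to a given curve or point, with $B$ irreducible and fibers of positive dimension. Its geometric generic fiber is irreducible if $P\times_BP$ has only one dominating component. The points of $P\times_BP$ are chains as in Section 4. Those with $\delta=0$ form a vector bundle over an irreducible variety. So it is enough to show that $\delta=0$ on each dominating component.

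Second, suppose that the curves of a component $M$ cover $X$. If some component of the general fiber of $ev$ on $M$ is invariant under monodromy, then that fiber is irreducible.

\subsection{Index at least two}

\begin{proof}[Proof of Theorem \ref{flat}(b),(c)]
By (a), the stack is a local complete intersection of the expected dimension. Moreover, in each component of each boundary stratum, the nodes of the general member map to general points of $X$. A component which is not main consists of covers of lines, and then $\iota=2$. These covers form a single component, which is generically smooth.

Take a general line, and attach two general members of components of the family of other lines meeting it. These trees are tame with $\kappa=0$. By \eqref{tame} they are not coplanar, so $\delta=0$. Hence the other lines meeting a general line form an irreducible family, and two general ones are disjoint. So there are embedded combs of free lines of every degree. Smoothing them shows that $R_e(X)\ne\emptyset$.

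Every component with $e\ge2$ meets the boundary. This is clear for covers of lines, and follows from bend-and-break if $\iota e-2\ge D$. If $\iota e\le D+1$, a main component has $\kappa=0$. So $t=0$, by \eqref{tame} and Lemma \ref{small}(i). The pairs $(F,\text{rational normal curve})$ form an irreducible variety, so monodromy permutes the main components transitively. One of them contains a comb, so all meet the boundary.

A component which meets the boundary contains a component of a boundary divisor. Repeating this on the pieces, we find that every component contains a tree of free lines. It is therefore generically smooth, and the stack is reduced. This argument imposes only finitely many conditions on $X$, and what follows takes place on a fixed $X$.

We show by induction that for $e\ge2$ there is a unique main component $M_e$, and that the general fiber of $ev$ on it is irreducible. Put $M_1=F(X)$.

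If $\iota\ge3$, smooth all of the tree except one leaf. This shows that each component contains the family of unions of a line and a general member of $M_{e-1}$, which is irreducible. The unions whose line passes through a general point $x$ form an irreducible family. They single out an invariant component of the fiber over $x$.

Let $\iota=2$. The lines of a tree in a main component are not all equal. For $e=2$, such trees form an irreducible family by the second paragraph. For $e\ge3$, we can remove a leaf so that the remaining lines are not all equal. So each main component contains the irreducible family of unions of a line and a general member of $M_{e-1}$. This proves uniqueness.

For a line $L$ through a general point $x$, consider the unions of $L$ with a general member of $M_{e-1}$ meeting it (a different line, if $e=2$). They form an irreducible family, which lies in a component $K(L)$ of the fiber over $x$. Let $L'$ and $L''$ be two other lines through $x$. Attach $L$, $L'$ and $e-2$ copies of $L''$ to a contracted component carrying the marked point. This is a smooth point of the fiber which lies on both $K(L)$ and $K(L')$. So $K(L)$ is independent of $L$, and hence invariant.
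\end{proof}

\subsection{Index one}

From now on $X$ is as in Theorem \ref{main}. The lines sweep out an irreducible divisor $\Lambda\subset X$. By Corollary \ref{free}, for $e\ge2$ the general member of a main component is free. The other components whose general member is a free map from $\PP^1$ consist of covers of conics.

\begin{lemma}\label{break}
Let $M$ be a component of degree $e\ge3$ whose general member is a free map from $\PP^1$. Then $M$ contains a union $A\cup B$, where $A$ is a general member of such a component of lower degree. Here $B$ is either a line or a free conic attached at a general point of $A$.
\end{lemma}

\begin{proof}
Fix a general point of $X$, represented by a vector $p$. Let $P$ be the scheme of vectors of polynomials $f=p\tau^e+a_1\tau^{e-1}+\dots+a_e$ with $F(f)=0$. It is defined by $ne$ weighted homogeneous equations in $(n+1)e$ variables.

Write $f=gf_0$, where $g$ is monic and $f_0$ is a morphism of degree $e_0$ with $f_0(\infty)=p$. Such an $f_0$ is free or constant, so it depends on $e_0$ parameters. Each stratum of $P$ therefore has dimension $e$, and the stratum $e_0=e$ is smooth. Thus $P$ is a complete intersection and a weighted cone. By \cite{Ha} it is connected in codimension one.

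Let $K$ be a component of $P$ whose general point lies in $M$. The stratum $e_0=0$ is another component. So $K$ meets some other component along a divisor, at whose general point $e_0<e$. Over this point, the limit of the graphs is the graph of $f_0$ with vertical trees at the roots of $g$. The degree of each tree is the multiplicity of the root \cite{Gi}.

A simple root must lie in $f_0^{-1}(\Lambda)$, which is finite or empty since $p\notin\Lambda$. If $g$ has $j_1$ simple and $j_2$ multiple roots, we get
$$e_0+j_1+2j_2-1\le e-1\le e_0+j_2 .$$
So $g$ has exactly one root, which is simple or double, and equality holds. Thus $f_0$ is general in its component, and a double root is a general point. A stable map of degree two through a general point of $X$ is a free conic.
\end{proof}

Since $X$ is uniruled, the lemma shows that it is covered by conics. Finitely many pass through a general point. By \eqref{pic}, each main component of degree two contains at least two of them.

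\begin{lemma}\label{base}
\begin{itemize}
\item[(i)] For $2\le e\le4$, the general member of a main component is a rational normal curve. Monodromy over $H$ permutes the main components transitively.
\item[(ii)] Let $Q$ be a general conic. The pairs consisting of a general point $x\in Q$ and a conic $Q'\ne Q$ through $x$ form an irreducible family.
\item[(iii)] The twisted cubics through a general point form an irreducible family, if there are any.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Here $\kappa=0$, so $t=0$ by \eqref{tame} and Lemma \ref{small}(ii).

(ii), (iii) We must show that $\delta=0$ for the chains $Q'\cup Q\cup Q''$, and for the unions of two cubics through a general point. These have $E=6$ and $\kappa=0$. Two of the conics are not coplanar, since one of them moves and $X$ contains no plane. So $s\ge3$, and for $s\ge4$ the curves are tame by the criterion of \cite{EK}.

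If $s=3$, then $h_\Gamma(2)\ge5$ and $h_\Gamma(3)=6$. Hence $\delta\le4m$, and \eqref{basic} gives $m\ge3(D-3)$. As $m\le D$, the multidegree is $(2,2,3)$ or $(2,2,2,2)$. The moving curves sweep out a surface in the $\PP^3$. It is not a plane or a quadric, by Proposition \ref{sweep}. So all the quadrics among the equations contain this $\PP^3$. This imposes at least $20$, respectively $40$, conditions on a Grassmannian of dimension $16$, respectively $20$, which is impossible for general $X$.

For $s=4,5$ we specialize $\widetilde C$ to the chain of six lines with vertices $v_0,\dots,v_6$.

If $s=4$, then \eqref{tame} forces $\gamma=0$ and $\delta_2=2$. But a general projection of the chain to $\PP^4$ has $\delta_2\le1$. To see this, take $v_1,\dots,v_5$ as a basis. The quadrics containing the four middle lines are spanned by the six monomials $x_ix_j$ with $|i-j|\ge2$. The conditions $q(v_0,v_1)=q(v_5,v_6)=q(v_0,v_0)=0$ on such a quadric $q$ are independent. So $h(2)\ge12$, a contradiction.

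If $s=5$ and $\delta>0$, then $\delta_2=1$. For the projection of the chain from a point $w$, this means that there is a $w'\ne0$ with $w_iw'_j+w_jw'_i=0$ whenever $|i-j|\ge2$. If $w$ had five non-zero coordinates, three of them would be pairwise non-adjacent, and this would force $w'=0$. So such $w$ form a set of dimension at most $3$ in $\PP^6$. By semicontinuity $\gamma\ge3$, and \eqref{tame} gives $\kappa\ge D-2>0$, a contradiction.

If $s=6$, then $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $e=1$ was recalled in Section 2. We show by induction that for $e\ge2$ there is exactly one main component $M_e$, and that for $e\ge3$ the general fiber of $ev$ on $M_e$ is irreducible.

For $a,b\ge2$, let $\Delta(a,b)$ be the family of unions of distinct general members of $M_a$ and $M_b$ which meet at a general point. It is irreducible, by the inductive hypothesis if $\max(a,b)\ge3$ and by Lemma \ref{base}(ii) otherwise.

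\emph{Degrees $2,3,4$.} Let $Q$ be a conic through a general point $x$. By Lemma \ref{base}(ii), the other conics through $x$ all lie in one component, and one of them lies in the component of $Q$. So $M_2$ is unique, and monodromy acts doubly transitively on the conics through $x$.

Smoothing the union of a general conic and a line meeting it gives a main component of degree three. Lemma \ref{base}(i),(iii) then settles $e=3$.

For $e=4$, the component containing $\Delta(2,2)$ is invariant under monodromy over $H$. So it is the only main component. For $x\in Q$, the unions of $Q$ with other conics meeting it lie in a single component $K(Q)$ of the fiber over $x$. Attach two conics $Q,Q'$ through $x$ to a contracted component carrying the marked point. This shows that $K(Q)=K(Q')$, so the fiber is irreducible.

\emph{Uniqueness for $e\ge5$.} A general line $L$ meets free curves $A\in M_a$ and $B\in M_b$ at distinct points, for any $a,b\ge2$ with $a+b=e-1$. The chain $A\cup L\cup B$ is a smooth point. Smoothing one node or the other shows that it lies in the closures of both $\Delta(a+1,b)$ and $\Delta(a,b+1)$. So all the families $\Delta(a',b')$ of total degree $e$ lie in one main component $M_e$.

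Let $M$ be any main component, and take $A\cup B\in M$ as in Lemma \ref{break}. If $A$ is birational and $B$ is a conic, this point lies in $\Delta(e-2,2)$.

If $A$ is birational and $B$ is a line, specialize $A$ to a general member of $\Delta(2,e-3)$. Its node is not on $\Lambda$, so the line is attached to one of the two pieces, away from the node. This is a smooth point. Smoothing the line with that piece gives a point of some $\Delta(a',b')$.

Finally, suppose that $A$ is a multiple cover of a conic $Q$. Then $B\ne Q$, since otherwise $A\cup B$ would be a smooth point of a component of covers. Specialize $A$ to a chain of copies of $Q$, with $B$ attached to the first. Smoothing everything except the last copy gives a point of $\Delta(e-2,2)$. In all cases $M=M_e$.

\emph{The fibers for $e\ge5$.} For a conic $Q$ through a general point $x$, the unions of $Q$ with general members of $M_{e-2}$ meeting it form an irreducible family. Let $K(Q)$ be the component of the fiber over $x$ which contains it. Fix a general $A\in M_{e-2}$ through $x$. Then $K(Q)$ contains the curve obtained by attaching $Q$ and $A$ to a contracted marked component.

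The universal conic defines a finite cover of $X$ of degree at least two. As $X$ is simply connected, this cover is branched along a divisor, and $A$ meets that divisor transversally. So by sliding the conic along $A$ we can carry some $Q$ to a different conic $Q'$ through $x$, passing only through smooth points of the fiber. Then $K(Q)=K(Q')$. By double transitivity all the $K(Q)$ coincide, and the fiber is irreducible.

\emph{Smoothness of the curves.} It remains to see that the general $f\in M_e$ is an embedding. For $e\le4$ this is Lemma \ref{base}(i). Let $e\ge5$. The curves through a general point $x$ sweep out an irreducible variety $S_x$, whose dimension is the rank of the ample part of $f^*T_X$. This rank is at least two, since these curves move.

If the rank were two, then $f$ would still move after fixing a second point $x'$ on it, and we would have $S_x=S_{x'}$. The map $x\mapsto S_x$ would then contradict \eqref{pic}. So the rank is at least three. For $a\ne b$ in $\PP^1$, each of the conditions $f(a)=f(b)$ and $df(a)=0$ therefore has codimension at least three among the deformations of $f$. Hence the general deformation is an embedding.
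\end{proof}

\end{document}
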